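\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\Kn}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Extension for manifolds with vanishing curvature]{Sharp Fourier Extension in $\R^n$ for Manifolds with Vanishing Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Knapp examples decide whether the extension operator of a real-analytic submanifold of $\R^n$ maps $L^p$ to $L^q$, endpoints included, whenever $q>\max\{2n,np',(n-1)p\}$. The dimension, the codimension and the degeneracy of the curvature are arbitrary. For smooth manifolds we determine the local extension constants, up to $\delta^{-\ep}$, in a larger range.
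\end{abstract}

\maketitle

\section{Introduction}

To a smooth map $\Phi:[0,1]^k\to\R^n$, $n\ge2$, we attach the extension operator
$$E^\Phi g(x)=\int_{[0,1]^k}g(y)\,e(x\cdot\Phi(y))\,dy,\qquad e(z)=e^{2\pi iz}.$$
We assume nothing about curvature, and $\Phi$ need not be an immersion. Our subject is the inequality
\begin{equation}\label{ext}
\|E^\Phi g\|_{L^q(\R^n)}\le C\|g\|_{L^p},\qquad 1<p,q<\infty.
\end{equation}
If $\Pi$ is an ellipsoid and $g$ is the indicator of $\Phi^{-1}(\Pi)$, then $|E^\Phi g|\ge\frac12|\Phi^{-1}(\Pi)|$ on a dual ellipsoid of volume about $|\Pi|^{-1}$. These Knapp examples show that \eqref{ext} requires
\begin{equation}\label{knapp}
\sup_\Pi\,|\Phi^{-1}(\Pi)|^{1/p'}\,|\Pi|^{-1/q}<\infty.
\end{equation}
This is Oberlin's affine curvature condition \cite{Ob03}, whose geometry was studied in all codimensions by Gressman \cite{Gr}. We prove that it is also sufficient when $q$ is large.

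Biswas, Gilula, Li, Schwend and Xi \cite{BGLSX} extended the decoupling theorem of Bourgain and Demeter \cite{BD} to analytic plane curves with vanishing curvature. Later work reached all smooth surfaces in $\R^3$ \cite{LY,GMO} and all convex plane curves \cite{Roy}. Sharp results on \eqref{ext} with vanishing curvature have had a similar reach. They cover curves \cite{Ch,So,St16}, convex hypersurfaces of finite line type when $p=2$ \cite{Io}, hypersurfaces with affine surface measure in a partial range \cite{Ob12}, and particular classes of surfaces, as in \cite{BMV,SS,DV}. The closest predecessor of this paper is the monograph of Ikromov and M\"uller \cite{IM}, which uses Newton polyhedra to settle the case $p=2$ for analytic surfaces in $\R^3$. We treat every dimension and codimension. Our model case is that of analytic maps, where there is no loss.

\begin{theorem}\label{model}
Let $\Phi$ be real-analytic near $[0,1]^k$, and let
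\begin{equation}\label{range}
q>\max\{2n,\ np',\ (n-1)p\}.
\end{equation}
Then \eqref{ext} holds if and only if \eqref{knapp} holds. If $\Phi$ is a polynomial, the best constant in \eqref{ext} is comparable to the supremum in \eqref{knapp}, with constants depending only on $k,n,p,q$ and the degree.
\end{theorem}

For smooth maps we localize to a ball.

\begin{definition}
The \emph{Knapp constant at scale $\delta$}, written $\Kn_\delta$, is the supremum in \eqref{knapp} over the ellipsoids all of whose semi-axes are at least $\delta$.
\end{definition}

\begin{theorem}\label{main}
Let $\Phi:[0,1]^k\to\R^n$ be smooth, and assume one of the following:
\begin{enumerate}
\item $q\ge\max\{2n,\ np',\ (n-1)p\}$;
\item $p\le2$ and $q\ge\max\{p',\ \lfloor n^2/4\rfloor p\}$.
\end{enumerate}
Then for all $\ep>0$ and $0<\delta\le1$,
$$\Kn_\delta\lesssim\|E^\Phi\|_{L^p\to L^q(B_{1/\delta})}\lesssim_\ep\delta^{-\ep}\Kn_\delta.$$
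\end{theorem}

Condition \eqref{knapp} depends only on the ratio $q/p'$. Case (2) covers every ratio $q/p'\ge1$, once $p$ is close enough to $1$.

Often \eqref{knapp} itself forces \eqref{range}, and then Theorem \ref{model} is a complete answer.

\begin{corollary}\label{complete}
Let $\Phi$ be real-analytic near $[0,1]^k$. In each of the following cases, \eqref{ext} and \eqref{knapp} are equivalent for every $q$.
\begin{enumerate}
\item $n$ is sufficiently large in terms of $k$ and $p$. For $p\le2$ it is enough that $n\ge\binom{2k+1}{k}-1$.
\item $p\le2$, $n=k+1$, and $\Phi(y)=(y,\varphi(y))$, where $\varphi$ vanishes to order greater than $k^2$ at some point.
\end{enumerate}
\end{corollary}

We also obtain a sharp decoupling inequality for every smooth manifold.

\begin{corollary}\label{dec}
Let $\Phi,p,q$ be as in Theorem \ref{main}. Partition $[0,1]^k$ into cubes $\Delta$ of side $\delta$, and let $f_\Delta$ have Fourier support within $\delta$ of $\Phi(\Delta)$. Then
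$$\Big\|\sum_\Delta f_\Delta\Big\|_q\lesssim_\ep\delta^{\frac nq-\frac k{p'}-\ep}\,\Kn_\delta\Big(\sum_\Delta\|f_\Delta\|_q^p\Big)^{1/p},$$
and the constant is best possible up to $\delta^{-\ep}$.
\end{corollary}

Some restriction on the exponents is unavoidable. For the plane curves $(t,t^m)$, $m\ge2$, the part of the Knapp line $q=(m+1)p'$ on which \eqref{ext} holds is exactly \eqref{range}; see \cite{So}. We do not claim that our ranges are optimal when $n\ge3$. In particular, we do not decide whether \eqref{knapp} suffices for $p=2$ and every $q$ in all dimensions.

The proof is an induction on the volume of an ellipsoid containing the frequency support, driven by the broad--narrow method of Bourgain and Guth \cite{BG}. We take the narrow sets to be almost critical sets of linear functions. By Sard's theorem these lie in a few thin slabs, so the induction never leaves the class of convex sets and no classification of singularities is needed. The slabs vary with $x$, and a chaining argument in the manner of Dudley \cite{Du} and Christ--Kiselev \cite{CK} removes this dependence. O-minimality keeps the constants uniform; it was used for oscillatory integrals in \cite{BGZZ}.

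Section 2 proves Theorem \ref{model}. Section 3 proves Theorem \ref{main} and the corollaries, and closes with an estimate for exponential sums.

\medskip
\noindent{\bf Notation.} We write $A\lesssim_\ep A'$ for $A\le C_\ep A'$. Constants may always depend on the dimensions, the exponents, and the map or family in question, but not on the member of a family.

The closed unit ball is $B$, and $B_R=RB$. The orthogonal projection onto a subspace $V$ is $P_V$, and we identify $V$ with $\R^{\dim V}$ by any orthonormal basis. The $j$th largest singular value of a matrix $A$ is $\sigma_j(A)$; it is zero for $j>\rank A$.

In each dimension $d$ we put $\omega_R(x)=R^{-d}(1+|x|/R)^{-2d}$, and we fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $B$ and $\widehat\psi$ supported in $B_{1/2}$.

\section{Proof for the model case of analytic $\Phi$}

A \emph{tame family} is a family of measures $\mu_t=(\Phi_t)_*(w_t\,dy)$ on $\R^n$, where $\Phi_t(y)$ and $w_t(y)\ge0$ are globally subanalytic functions of $(t,y)\in\R^l\times\R^k$. Globally subanalytic means definable in the structure $\R_{\rm an}$. This covers semialgebraic functions and restrictions of analytic functions to compact cubes. By adding parameters, we may assume that a tame family is closed under invertible affine maps and positive multiples. Put
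$$E_\mu g(x)=\int g(\xi)e(x\cdot\xi)\,d\mu(\xi),\qquad \Kn(\mu)=\sup_\Pi\mu(\Pi)^{1/p'}|\Pi|^{-1/q}.$$
Taking conditional expectations shows that $E^\Phi$ has the same norm as $E_\mu$ for $\mu=\Phi_*(\one_{[0,1]^k}dy)$. So the next result contains Theorem \ref{model}.

\begin{proposition}\label{tame}
Assume \eqref{range}. Uniformly for $\mu$ in a tame family,
$$\|E_\mu g\|_{L^q(\R^n)}\lesssim\Kn(\mu)\|g\|_{L^p(\mu)}.$$
\end{proposition}

Below, \emph{definable} refers to the o-minimal structure $\R_{\rm an,exp}$. We use the following facts.
\begin{enumerate}
\item[(O1)] The members of a definable family have boundedly many connected components. Definable choice holds, and definable bijections preserve dimension. Members of dimension at most $d$ that lie in a fixed ball have bounded $d$-dimensional measure \cite{DM,YC}.
\item[(O2)] If $w(t,y)\ge0$ is globally subanalytic, then the set of $t$ with $\int w(t,y)\,dy<\infty$ is definable, and the integral is a definable function on it \cite{CLR}.
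\item[(O3)] (Yomdin--Gromov.) In a definable family of nonempty sets of dimension at most $r$ in a fixed ball, each member is the union of the images of boundedly many $C^2$ maps on $(0,1)^r$. These maps have uniformly bounded first and second derivatives, and range over a definable family \cite{PW,BvdD}.
\item[(O4)] The Hausdorff limits of a definable family of compact subsets of $B$ all belong to a single definable family of compact sets \cite{LS}.
\end{enumerate}
A \emph{chart system} is a $C^2$ map $F:X\to B$, where $X$ is a disjoint union of boundedly many open unit cubes of equal dimension. It is understood that $F$ ranges over a definable family and has uniformly bounded first and second derivatives.

\begin{lemma}\label{charts}
Let $\mu$ range over a tame family, with $0<m=\mu(B)<\infty$. There are a chart system $F:X\to B$ and a Borel function $0\le h\lesssim1$ such that $\mu|_B=F_*(mh\,du)$.
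\end{lemma}

\begin{proof}
Write $\mu=\Phi_*(w\,dy)$, and let $y$ have the law $m^{-1}w\one_{\Phi^{-1}(B)}dy$. This law is the image of Lebesgue measure on $(0,1)^k$ under the Knothe--Rosenblatt map $\Xi$. Here $\Xi_j(u)$ is the $u_j$-quantile of $y_j$, conditioned on $y_i=\Xi_i(u)$ for $i<j$. The conditional distribution functions are quotients of integrals as in (O2). Hence, uniformly in $\mu$, the map $\Psi=\Phi\circ\Xi$ is definable and takes values in $B$ off a definable null set. Set $\Psi=0$ on that set.

By (O3), the graph of $\Psi$ is parametrized by a map $(\phi,F):X\to(0,1)^k\times B$. Since $\phi$ is Lipschitz, every Borel set $U\subset B$ satisfies
$$\mu(U)=m|\Psi^{-1}(U)|=m|\phi(F^{-1}U)|\lesssim m|F^{-1}(U)|.$$
The Radon--Nikodym theorem now gives $h$.
\end{proof}

In this situation we write $d\lambda=mh\,du$ and
$$TG(x)=\int_XG(u)\,e(x\cdot F(u))\,d\lambda(u).$$
Then $T(g\circ F)=E_\mu g$ for $g$ supported in $B$. Conversely, $TG=E_\mu g$ where $g$ is the conditional expectation of $G$. This $g$ has no larger $L^s$ norm than $G$, and it is supported in $U$ if $G$ is supported in $F^{-1}(U)$.

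The next lemma is a form of Yomdin's quantitative Sard theorem \cite{YC}.

\begin{lemma}\label{sard}
If $F:X\to\R^d$ is a chart system, then $|F(\{\sigma_d(DF)\le\eta\})|\lesssim\eta$.
\end{lemma}

\begin{proof}
By definable choice, $\{\sigma_d(DF)\le\eta\}$ has a definable subset that $F$ maps bijectively onto the image. This subset has dimension at most $d$, so its $d$-dimensional measure is bounded. The $d$-dimensional Jacobian of $F$ on it is $O(\eta)$, and the area formula applies.
\end{proof}

Cut $X$ into cubes $\tau$ of side $\kappa$, which we call \emph{caps}. Let $A_\tau$ be the value of $DF$ at the center of $\tau$. For a subspace $V\subset\R^n$ and an integer $r\ge0$, put
\begin{equation}\label{Y}
Y_\eta(V,r)=\bigcup\{\tau:\sigma_{r+1}(P_VA_\tau)<\eta\}.
\end{equation}
A family of unions of caps \emph{has $D$ parameters} if it cuts out $O(j^D)$ different subsets of any collection of $j$ caps. The condition in \eqref{Y} is semialgebraic in $(V,A_\tau,\eta)$. By Warren's bound on sign patterns \cite[Chapter 5]{Ma}, the sets \eqref{Y} with $\dim V=v$ have $v(n-v)$ parameters, uniformly in $\kappa$ and $\eta$.

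\begin{lemma}\label{chain}
Let a measure space $(X,\lambda)$ be divided into finitely many caps. Let $\mathcal Y$ be a family with $D\ge1$ parameters, and let $s\ge1$ and $q>Ds$. Let $\mathcal T$ be a nonnegative sublinear operator such that $\|\mathcal TG\|_q\le M\|G\|_s$ whenever $G$ is supported in a member of $\mathcal Y$. Then for every $G$,
$$\Big\|\max_{Y\in\mathcal Y}\mathcal T(G\one_Y)\Big\|_q\lesssim M\|G\|_s,$$
with a constant independent of the number of caps.
\end{lemma}

\begin{proof}
Normalize so that $\nu=|G|^s\lambda$ is a probability measure. Let $\mathcal Y_j$ be a maximal subfamily whose distinct members satisfy $\nu(Y\triangle Y')>2^{-j}$, and let $N$ be its cardinality. If $N\ge2$, then with positive probability $\lceil2^{j+1}\log N\rceil$ independent samples from $\nu$ distinguish all members of $\mathcal Y_j$. Hence $N\lesssim(2^j\log N)^D$, and so $N\lesssim2^{jD'}$ for a fixed $D'\in(D,q/s)$.

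The family $\mathcal Y_0$ has one member. For large $j$, each member of $\mathcal Y$ agrees with one of $\mathcal Y_j$ up to a $\nu$-null set. Give each $Y\in\mathcal Y_j$ a parent $Y'\in\mathcal Y_{j-1}$ with $\nu(Y\triangle Y')\le2^{1-j}$. Then
$$\mathcal T(G\one_Y)\le\mathcal T(G\one_{Y'})+\mathcal T(G\one_{Y\setminus Y'})+\mathcal T(G\one_{Y'\setminus Y}),$$
and the hypothesis applies to the last two terms. Telescope, and bound the maximum at each level by an $\ell^q$ sum. The result is $O(M\sum_j2^{jD'/q-j/s})=O(M)$.
\end{proof}

From now on $\alpha=p'/q$, so that $\Kn(\mu)\le1$ means $\mu(\Pi)\le|\Pi|^\alpha$ for all ellipsoids. In these terms, \eqref{range} reads
\begin{equation}\label{range2}
n\alpha<1,\qquad q>\max\{2n,\ \alpha^{-1}+n-1\}.
\end{equation}
For fixed $\alpha$ this is an open condition on $q$.

\begin{lemma}\label{local}
Assume \eqref{range}, and fix $p_1$ with $p<p_1<q/(n-1)$. There is $\gamma\in(0,1)$ with the following property. Let $\mu$ range over a tame family, with $\Kn(\mu)\le1$. Let $\mu(U)\le1$, and suppose that $\mu(U\cap\Pi')\le\rho\le1$ for all ellipsoids $\Pi'$ of volume $1$. If $\Pi$ is an ellipsoid and $g$ is supported in $U\cap\Pi$, then
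$$\|E_\mu g\|_q\lesssim_\ep\rho^\gamma|\Pi|^\ep\|g\|_{p_1}\qquad(0<\ep\le\gamma).$$
\end{lemma}

\begin{proof}
Fix a ball $W$. Let $M(t)$ be the best constant in $\|E_\mu g\|_{L^q(W)}\le M(t)\|g\|_{p_1}$ over all $g$ as above with $|\Pi|=t$. We claim that for all $K\ge1$,
\begin{equation}\label{rec}
M(t)\le C_0M(C_0t/K)+C_K\rho^\gamma\min\{1,t\}^\gamma,
\end{equation}
where $C_0$ is independent of $K$, and both constants are independent of $W$.

This implies the lemma. Indeed, H\"older's inequality gives $M(t)\le|W|^{1/q}\min\{1,t^\alpha\}^{1/p_1'}$, so $\Theta=\sup_tt^{-\ep}M(t)$ is finite if $\gamma\le\alpha/p_1'$. Choose $K$ with $C_0(C_0/K)^\ep\le\frac12$. Then \eqref{rec} gives $\Theta\le2C_K\rho^\gamma$, and we let $W$ increase to $\R^n$.

To prove \eqref{rec}, write $\Pi=\xi_0+LB$. Apply Lemma \ref{charts} to $\mu$ in the coordinates $\xi=\xi_0+L\zeta$. Then $m=\mu(\Pi)\le t^\alpha$, and $|E_\mu g(x)|=|TG(L^{\top}x)|$ for $G(u)=g(\xi_0+LF(u))$. Take caps of side $\kappa\le cK^{-n}$, with $c$ small, and let $N$ be their number.

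Call $\tau$ \emph{significant} at a point if $|T(G\one_\tau)|\ge|TG|/(2N)$ there. If a union of caps $Y$ contains all the significant ones, then $|TG|\le2|T(G\one_Y)|$ at that point. Let $\mathcal Y$ consist of the sets $Y_{1/K}(V,0)$ with $\dim V=1$.

Suppose that no member of $\mathcal Y$ contains all the significant caps. Then for every unit vector $v$, some significant cap has $|A_\tau^{\top}v|\ge1/K$. So we can successively choose significant caps $\tau_1,\dots,\tau_n$ and columns $a_j$ of $A_{\tau_j}$ such that each $a_j$ is at distance $\gtrsim1/K$ from the span of its predecessors. Call a tuple of caps \emph{broad} if it has such columns; then $|\det(a_1,\dots,a_n)|\gtrsim K^{-n}$. We have shown that
\begin{equation}\label{bn}
|TG|\le2\max_{Y\in\mathcal Y}|T(G\one_Y)|+2N\max_{\rm broad}\prod_{j=1}^n|T(G\one_{\tau_j})|^{1/n}.
\end{equation}

\emph{The narrow term.} On $Y=Y_{1/K}(\R v,0)$ we have $|D(v\cdot F)|\le2/K$. By Lemma \ref{sard} and (O1), $v\cdot F(Y)$ lies in $O(1)$ intervals of length $O(1/K)$. Thus $\xi_0+LF(Y)$ lies in $O(1)$ ellipsoids of volume $C_0t/K$. The family $\mathcal Y$ has $n-1$ parameters, and $q>(n-1)p_1$. Apply Lemma \ref{chain} on the part of $X$ lying over $U$. It bounds the contribution of this term by $C_0M(C_0t/K)$.

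\emph{The broad term.} Write points of $\tau_j$ as $(u_j,w_j)$, where $u_j\in\R$ is the coordinate belonging to the column $a_j$. For fixed $w_1,\dots,w_n$, the map
$$(u_1,\dots,u_n)\mapsto\sum_jF(u_j,w_j)$$
has Jacobian $\gtrsim K^{-n}$. Its fibers are therefore discrete, and by (O1) they have bounded cardinality. Change variables, apply Plancherel's theorem, and integrate in the $w_j$ by Minkowski's inequality. This gives
$$\Big\|\prod_j\int_{\tau_j}G_j\,e(x\cdot F)\,du\Big\|_{s'}\lesssim_K\prod_j\|G_j\|_{L^s(du)}$$
for $s=2$. The case $s=1$ is trivial, so by interpolation we may take $s'=q/n$.

Put $a=(1-n\alpha)/q>0$ and $b=1/p_1'-n/q$. Since $p_1>p$, we have $\alpha b>a$; in particular $b>0$. Take $G_j=mhG$, undo the change of variables $x\mapsto L^{\top}x$, and use H\"older's inequality. The broad term contributes at most
$$C_Kt^{-1/q}m^{n/q}\|g\|_s\le C_Kt^{-a}\mu(U\cap\Pi)^b\|g\|_{p_1}.$$
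For $t\ge1$ we have $\mu(U\cap\Pi)\lesssim\min\{1,\rho t\}$, and for $t\le1$ we have $\mu(U\cap\Pi)\le\min\{t^\alpha,\rho\}$. Hence $t^{-a}\mu(U\cap\Pi)^b\lesssim\rho^\gamma\min\{1,t\}^\gamma$ for small $\gamma$. This proves \eqref{rec}.
\end{proof}

It remains to remove the factor $|\Pi|^\ep$. We sort Knapp examples by shape, in the spirit of \cite{St19}.

\begin{proof}[Proof of Proposition \ref{tame}]
The range \eqref{range2} is open and $p<q$. By real interpolation with $\alpha$ fixed, it suffices to prove $\|E_\mu\one_U\|_q\lesssim\Kn(\mu)\mu(U)^{1/p}$. This inequality is unchanged when $\mu$ is dilated or multiplied by a constant. So we may assume $\Kn(\mu)=\mu(U)=1$.

\emph{Step 1: different shapes interact weakly.} Let $\Pi_i=\xi_i+L_iB$ be ellipsoids of volume $1$, and let $f_i=E_\mu g_i$ with $|g_i|\le\one_{\Pi_i}$. Define the pseudometric
$$d(i,j)=\log\max\{\|L_i^{-1}L_j\|,\|L_j^{-1}L_i\|\}.$$
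We claim that for some $c>0$,
\begin{equation}\label{shapes}
\|f_if_j\|_{q/2}\lesssim\exp(-c\,d(i,j)).
\end{equation}
Choose $q_0<q$ satisfying \eqref{range2}. Lemma \ref{local} gives $\|f_i\|_{q_0}\lesssim1$. Since $f_i$ has Fourier support in $\Pi_i$, we have $|f_i|^{q_0}\lesssim|f_i|^{q_0}*(\omega_1\circ L_i^{\top})$. Therefore
$$\int|f_if_j|^{q_0}\lesssim\sup_z\int\omega_1(L_i^{\top}x)\,\omega_1(L_j^{\top}(x-z))\,dx\lesssim\exp(-d(i,j)).$$
For the last bound, exchange $i$ and $j$ if necessary and change variables so that $L_i$ is the identity. The second weight is then concentrated on a slab of width $\exp(-d(i,j))$. As $f_if_j$ is also bounded in $L^{q_0/2}$ and in $L^\infty$, H\"older's inequality gives \eqref{shapes}.

\emph{Step 2: decomposition of $U$.} For $N=2,4,8,\dots$ in turn, do the following. As long as some ellipsoid of volume $1$ meets the remainder of $U$ in measure greater than $1/N$, remove that intersection. Let $U_N$ be the set removed at stage $N$. Then $U=\bigcup_NU_N$ up to a null set, and $\mu(U_N\cap\Pi')\le2/N$ whenever $|\Pi'|=1$. Moreover, $U_N$ is a disjoint union of fewer than $N$ sets $U^i\subset\Pi_i=\xi_i+L_iB$, where $|\Pi_i|=1$ and $\mu(\Pi_i)>1/N$. It suffices to prove
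\begin{equation}\label{goal}
\|E_\mu\one_{U_N}\|_q\lesssim N^{-\gamma/4}.
\end{equation}

Put $\ep=\gamma/4$ and $D=\Lambda\log N$, with $\Lambda$ a large constant. We group the indices $i$ by the ball-growing method of \cite{Aw}. Around any index, there is an integer $0\le j\le1/\ep$ such that the $d$-ball of radius $(j+1)D$ has at most $N^\ep$ times as many elements as the ball of radius $jD$. Call the smaller ball a \emph{cluster}, set the larger ball aside, and repeat among the remaining indices. This produces clusters at mutual distance greater than $D$, which together contain a fraction at least $N^{-\ep}$ of the indices. Call this a \emph{round}, and start again with the indices not yet in a cluster. After $O(N^\ep\log N)$ rounds none is left.

\emph{Step 3: one cluster.} Let $\mathcal C$ be a cluster with center $i_0$, and put $\mathcal E=N^{\Lambda/\ep}L_{i_0}B$. Then $\Pi_i\subset\xi_i+\mathcal E$ for $i\in\mathcal C$, so these $\xi_i$ lie in
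$$\{\xi:\mu(\xi+\mathcal E)>1/N\}.$$
By (O1) and (O2), this set has $O(1)$ connected components.

Measure distances by the norm with unit ball $\mathcal E$, and suppose that a component contains two points at distance $\ell\ge1$. Then it contains a point at distance $3j$ from the first one for each integer $0\le j\le\ell/3$. The translates of $\mathcal E$ by these points are disjoint, and they lie in one translate of $2\ell\mathcal E$. Thus
$$\frac{\ell}{3N}\le\big((2\ell)^n|\mathcal E|\big)^\alpha.$$
Since $n\alpha<1$, this bounds $\ell$ by a fixed power of $N$.

So $U_{\mathcal C}=\bigcup_{i\in\mathcal C}U^i$ lies in $O(1)$ ellipsoids of volume $N^{\Lambda'}$, for a constant $\Lambda'\ge1$. Apply Lemma \ref{local} with $\rho=2/N$ and with $\ep/\Lambda'$ in place of $\ep$. It shows that $f_{\mathcal C}=E_\mu\one_{U_{\mathcal C}}$ satisfies
\begin{equation}\label{cluster}
\|f_{\mathcal C}\|_q\lesssim N^{\ep-\gamma}\mu(U_{\mathcal C})^{1/p_1}.
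\end{equation}

\emph{Step 4: one round.} With $f_i=E_\mu\one_{U^i}$, the clusters of a round satisfy
$$\Big|\sum_{\mathcal C}f_{\mathcal C}\Big|\le\Big(\sum_{\mathcal C}|f_{\mathcal C}|^q\Big)^{1/q}+N^2\max_{d(i,j)>D}|f_if_j|^{1/2}.$$
This follows by isolating the largest term and bounding each other term by its geometric mean with the largest. Since $q>p_1$, \eqref{cluster} bounds the $L^q$ norm of the first term by $O(N^{\ep-\gamma})$. By \eqref{shapes}, the second has norm $O(N^{-1})$ if $\Lambda$ is large. Summing over the rounds gives \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{main}}

Case (1) will follow from Proposition \ref{tame}. For case (2) we use whole tangent spaces in place of single tangent vectors. The tool is the following theorem of Bennett, Carbery, Christ and Tao \cite[Theorem 2.5]{BCCT}. Let $1\le\theta\le J$, and let $\pi_1,\dots,\pi_J$ be orthogonal projections of $\R^v$ such that $\dim V\le\frac\theta J\sum_j\dim\pi_jV$ for every subspace $V$. Then
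\begin{equation}\label{BL}
\int_{\R^v}\prod_jb_j(\pi_jz)^{\theta/J}\,dz\lesssim\prod_j\Big(\int b_j\Big)^{\theta/J}
\end{equation}
for nonnegative functions $b_j$ that vary by a bounded factor on unit balls.

This yields a version of the multilinear restriction theorems of \cite{BCT,BBFL}. We include the proof because we need uniformity, and maps that are not immersions.

\begin{lemma}\label{multi}
Let $1<p\le2$ and $1\le\theta\le J$. Let $\mathcal A$ be a compact set of $J$-tuples of $v\times k$ matrices, each satisfying
\begin{equation}\label{rank}
\dim V\le\frac\theta J\sum_j\rank(P_VA_j)\quad\text{for all subspaces }V\subset\R^v.
\end{equation}
For every $\ep>0$ there is $\kappa_0>0$ with the following property. Let $F_j:\tau_j\to\R^v$ be $C^1$ maps on cubes of side at most $1$, with $\|DF_j-A_j\|\le\kappa_0$ for some $(A_j)\in\mathcal A$. Then for $R\ge1$,
$$\Big\|\prod_j\Big|\int_{\tau_j}G_j\,e(x\cdot F_j)\,du\Big|^{1/J}\Big\|_{L^{\theta p'}(B_R)}\lesssim_{\ep}R^\ep\prod_j\|G_j\|_p^{1/J}.$$
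\end{lemma}

\begin{proof}
By compactness it is enough to treat one tuple. Let $H_j$ be the range of $A_j$, and put $d_j=\dim H_j$ and $\pi_j=P_{H_j}$. Then \eqref{BL} applies. Fix $K\ge2$. A \emph{$j$-graph} is a set of diameter $O(1)$ on which
$$|(1-\pi_j)(\xi-\xi')|\le K^{-1}|\pi_j(\xi-\xi')|.$$
Let $C(R)$ be the best constant in
\begin{equation}\label{vv}
\int_{\R^v}\prod_j\|f_{j,w}(x)\|_{L^p_w}^{\theta p'/J}dx\le C(R)\prod_j\Big(R^{d_j-v}\|\widehat{f_{j,w}}(\xi)\|_{L^p_{w,\xi}}^{p'}\Big)^{\theta/J}.
\end{equation}
Here $w$ runs over a measure space, and each $f_{j,w}$ has Fourier support within $1/R$ of a $j$-graph that may depend on $w$. The inequalities of H\"older, Minkowski and Hausdorff--Young give $C(R)\lesssim_K1$ for $1\le R\le K$. We claim that $C(KR)\lesssim C(R)$, uniformly in $K$.

Let the Fourier supports lie within $1/(KR)$ of $j$-graphs. Split $f_{j,w}=\sum_Qf_{j,w,Q}$ according to the cube $Q\subset H_j$ of side $1/R$ that contains $\pi_j\xi$. Put $m_{j,w,Q}(y)=\sup_{\pi_jx=y}|f_{j,w,Q}(x)|$. The Fourier support of $f_{j,w,Q}$ has width $O(1/(KR))$ in the directions normal to $H_j$. So the inequalities of Bernstein and Hausdorff--Young give
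$$\|m_{j,w,Q}\|_{p'}\lesssim(KR)^{(d_j-v)/p'}\|\widehat{f_{j,w,Q}}\|_p.$$
Hence, by Minkowski's inequality, the function
$$b_j=\Big(\int\sum_Q(m_{j,w,Q}*\omega_R)^p\,dw\Big)^{p'/p}$$
on $H_j$ satisfies $\int b_j\lesssim(KR)^{d_j-v}\|\widehat{f_{j,w}}\|_{L^p_{w,\xi}}^{p'}$. It varies by a bounded factor on balls of radius $R$.

Let $\psi_z(x)=\psi((x-z)/R)$. As $Q$ varies, the functions $f_{j,w,Q}\psi_z$ have boundedly overlapping Fourier supports of volume $O(R^{-v})$. Their $L^1$ norms are $O(R^v(m_{j,w,Q}*\omega_R)(\pi_jz))$. It follows that
$$\|\widehat{f_{j,w}\psi_z}\|_{L^p_{w,\xi}}^{p'}\lesssim R^vb_j(\pi_jz).$$
Apply \eqref{vv} at scale $R$ to the functions $f_{j,w}\psi_z$, and integrate against $R^{-v}dz$. By \eqref{BL}, rescaled, the left side of \eqref{vv} is
$$\lesssim C(R)R^{-v}\int\prod_j\big(R^{d_j}b_j(\pi_jz)\big)^{\theta/J}dz\lesssim C(R)\prod_j\Big(\int b_j\Big)^{\theta/J}.$$
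This proves the claim. Taking $K$ large in terms of $\ep$, we get $C(R)\lesssim_\ep R^\ep$.

Finally, write points of $\tau_j$ as $(u,w)$, where $u\in\R^{d_j}$ corresponds to $d_j$ independent columns of $A_j$. If $\kappa_0$ is small, then $F_j(\cdot,w)$ is a bi-Lipschitz parametrization of a $j$-graph. Put
$$f_{j,w}(x)=\psi(x/R)\int G_j(u,w)\,e(x\cdot F_j(u,w))\,du.$$
Schur's test gives $\|\widehat{f_{j,w}}\|_p\lesssim R^{(v-d_j)/p'}\|G_j(\cdot,w)\|_p$. The lemma follows from \eqref{vv} and H\"older's inequality in $w$.
\end{proof}

Case (2) of Theorem \ref{main} will be reduced to the following statement.

\begin{proposition}\label{mainprop}
Let $1<p\le2$ and $q>\max\{p',\lfloor n^2/4\rfloor p\}$. Let $R\ge1$, and let $\mu$ range over a tame family, with $\Kn(\mu)\le1$ and $d\mu\le R^nd\xi$. Then for $g$ supported in $B$,
$$\|E_\mu g\|_{L^q(B_R)}\lesssim_\ep R^\ep\|g\|_{L^p(\mu)}.$$
\end{proposition}

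We keep these exponents until the proposition is proved. Note that $\alpha=p'/q<1$.

We first set up a broad--narrow decomposition adapted to \eqref{rank}; compare \cite{GZ}. Let $F:X\to\R^v$ be a chart system with $v\le n$, cut into caps of side $\kappa$. Fix $0<\beta\le1$, $0<\ep_1<1$ and $\eta>0$, and put
$$\theta=\frac1{\beta(1-\ep_1)}.$$
Call $Y_\eta(V,r)$ \emph{narrow} if $r<\beta\dim V$. Call a $J$-tuple of caps \emph{broad} if no narrow set contains more than $\ep_1J$ of its entries. This is a closed condition on the matrices $A_{\tau_j}$, and it implies \eqref{rank}. So Lemma \ref{multi} applies uniformly to broad tuples, once $\kappa$ is small enough in terms of $\eta$ and the other parameters.

\begin{lemma}\label{dich}
There are integers $I$ and $J\ge\theta$, independent of $\eta$ and $\kappa$, such that all complex numbers $z_\tau$ satisfy
\begin{equation}\label{bn2}
\Big|\sum_\tau z_\tau\Big|\le2^{I+1}\max_{Y_1,\dots,Y_I\ \rm narrow}\Big|\sum_{\tau\subset Y_1\cap\dots\cap Y_I}z_\tau\Big|+C_\kappa\max_{\rm broad}\prod_{j=1}^J|z_{\tau_j}|^{1/J}.
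\end{equation}
\end{lemma}

\begin{proof}
The narrow sets form a set system of bounded Vapnik--Chervonenkis dimension, and hence so does the dual system \cite[Chapter 5]{Ma}. In such a system, every probability measure agrees within $\ep_1/4$, on all the sets, with the empirical measure of a tuple of any prescribed large length \cite{VC}.

Define significant caps as in Lemma \ref{local}. By the minimax theorem there are two possibilities. In the first, some probability measure on the significant caps gives each narrow set mass at most $\ep_1/2$. Then there is a broad $J$-tuple of significant caps, and the second term of \eqref{bn2} dominates. In the other, some random narrow set contains each significant cap with probability at least $\ep_1/2$. Then $I$ narrow sets cover the significant caps. The left side is at most twice the modulus of the sum over their union, and we apply inclusion--exclusion.
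\end{proof}

The narrow sets have $\lfloor n^2/4\rfloor$ parameters. We can therefore apply Lemma \ref{chain} $I$ times, taking the maximum over one $Y_i$ at a time. We record the result:
\begin{itemize}
\item[($*$)] If a linear operator has $L^p\to L^q$ norm at most $M$ on functions supported in a narrow set, then the corresponding first term of \eqref{bn2} has norm at most $C_IM$, with $C_I$ independent of $\eta$ and $\kappa$.
\end{itemize}

Narrow sets project close to sets of low dimension.

\begin{lemma}\label{limit}
Let $F:X\to\R^v$ be a chart system and let $r<v$. There is a definable family $\mathcal S$ of compact subsets of $B$, of dimension at most $r$, with the following property. For each $\eta_1>0$ there is $\eta_2>0$ such that every set $Z=F(\{\sigma_{r+1}(DF)\le2\eta_2\})$ lies within $\eta_1$ of a member of $\mathcal S$.
\end{lemma}

\begin{proof}
Apply (O4) to the closures of all these sets $Z$, as $F$ and $\eta_2$ vary. Let $\mathcal S$ consist of $\{0\}$ and the resulting subsets of $B$ of dimension at most $r$. If the lemma fails, there are sets $Z_i$, with $\eta_2\to0$, whose closures converge to a set $S$ of dimension greater than $r$. Then $|\pi S|>0$ for some coordinate projection $\pi$ onto $\R^{r+1}$.

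On the other hand, $|\pi Z_i|\to0$ by Lemma \ref{sard}. The boundary of $\pi Z_i$ has dimension at most $r$. So by (O3), the $s$-neighborhood of $\pi Z_i$ has measure at most $|\pi Z_i|+O(s)$ for $s\le1$. Hence $|\pi S|=0$, a contradiction.
\end{proof}

We also need a standard way to pass from extension estimates to decoupling.

\begin{lemma}\label{taylor}
Let $F$ be a Lipschitz map into $\R^v$, defined on a finite union of nonoverlapping $r$-dimensional cubes $Q$ of side $1/K$. Let $f_Q$ be bounded functions with Fourier support within $O(1/K)$ of $F(Q)$, and put $a_Q=|f_Q|*\omega_K$. For each $z\in\R^v$ there are functions $G_b$, indexed by multi-indices $b$, such that
$$\|G_b\|_p\le C^{|b|+1}K^{r/p'}\Big(\sum_Qa_Q(z)^p\Big)^{1/p}$$
and, for every union $\tau$ of the cubes and all $|y|\le K$,
$$\Big|\sum_{Q\subset\tau}f_Q(z+y)\Big|\le\sum_b\frac1{b!}\Big|\int_\tau G_b\,e(y\cdot F)\,du\Big|.$$
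\end{lemma}

\begin{proof}
Write $f_Q(z+y)\psi(y/K)=\int e(y\cdot\zeta)\phi_Q(\zeta)\,d\zeta$. Then $\phi_Q$ is supported within $O(1/K)$ of $F(Q)$, and $\|\phi_Q\|_1\lesssim a_Q(z)$. For $u\in Q$, expand $e(y\cdot(\zeta-F(u)))$ in powers of $y/K$, and then average over $u$. This gives the claim with
$$G_b(u)=K^r\int\big(2\pi iK(\zeta-F(u))\big)^b\phi_Q(\zeta)\,d\zeta\qquad(u\in Q).$$
\end{proof}

The next lemma is the main step. It shows that a function whose frequencies project close to a set of low dimension can be split into small convex pieces at almost no cost.

\begin{lemma}\label{gain}
Let $0<\ep<1$, $c>0$, $1\le v\le n$ and $0\le r\le\alpha v$. Let $\mathcal S$ be a definable family of compact subsets of $B\subset\R^v$ of dimension at most $r$. There is $\eta>0$ with the following property. Let $\mu$ be a finite measure on $B\subset\R^n$, let $R\ge1/\eta$, and suppose that
\begin{equation}\label{hyp}
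\|E_\mu g\|_{L^q(B_R)}\le M|\Omega|^\ep\|g\|_p
\end{equation}
whenever $g$ is supported in a convex set $\Omega\subset B$. If $\dim V=v$, $S\in\mathcal S$, and $g$ is supported where $\dist(P_V\xi,S)\le\eta$, then
$$\|E_\mu g\|_{L^q(B_R)}\le cM\|g\|_p.$$
\end{lemma}

\begin{proof}
We induct on the finitely many values of $r/v$. If $r=0$, then $S$ has $O(1)$ points. So $g$ is supported in $O(1)$ convex sets of volume $O(\eta)$, and \eqref{hyp} suffices.

Let $r\ge1$. By (O3), $S$ is the image of a chart system $F:X\to\R^v$ with $r$-dimensional cubes. On the set where $\dist(P_V\xi,S)\le\eta$, choose a Borel map $\xi\mapsto u(\xi)\in X$ with $|P_V\xi-F(u(\xi))|\le\eta$. For $Y\subset X$, let $g_Y$ be the restriction of $g$ to $\{u(\xi)\in Y\}$. Apply Lemma \ref{dich} to $z_\tau=E_\mu g_\tau(x)$, with
$$\beta=r/v,\qquad\ep_1=\ep/(2n),$$
and with a threshold $\eta_2$ in \eqref{Y}. We will choose $\eta_1$, $\eta_2$, $\kappa$ and $\eta$, in this order.

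\emph{The narrow term.} Let $Y=Y_{\eta_2}(V',r')$ be narrow, so that $V'\subset V$ and $r'/\dim V'<r/v$. Lemma \ref{limit}, applied to the chart systems $P_{V'}F$, gives a family $\mathcal S'$ for each pair $(\dim V',r')$. Choose $\eta_1$ so that the induction hypothesis holds for all these families, with $c/(2C_I)$ in place of $c$.

If $\eta_2$ and then $\kappa$ are small enough, then $P_{V'}F(Y)$ lies within $\eta_1/2$ of some $S'\in\mathcal S'$. Provided $\eta\le\eta_1/2$, the function $g_Y$ is thus supported where $\dist(P_{V'}\xi,S')\le\eta_1$. By the induction hypothesis and ($*$), the narrow term contributes at most $\frac c2M\|g\|_p$.

\emph{The broad term.} Take $\kappa$ so small that Lemma \ref{multi} also applies, with loss exponent $\ep_1$. Let $\eta=1/K$, where $K$ is a large multiple of $1/\kappa$. Cut $X$ into cubes $Q$ of side $1/K$, and put $f_Q=E_\mu g_Q$. Write $x=(z,z')\in V\times V^\perp$, and let $a_Q=|f_Q|*\omega_K$, with convolution in $z$ only.

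Fix a broad tuple and put $f=\prod_j|E_\mu g_{\tau_j}|^{1/J}$. Apply Lemma \ref{taylor} for fixed $z'$, use the subadditivity of $t\mapsto t^{1/J}$, and apply Lemma \ref{multi} on $B_K$ to each term. The sums over $b$ converge because of the factorials. Since $\theta p'\ge p'/\alpha=q$, H\"older's inequality gives
$$\Big(K^{-v}\int_{|y|\le K}f(z+y,z')^q\,dy\Big)^{1/q}\lesssim_\kappa K^{\ep_1+(r-v/\theta)/p'}\Big(\sum_Qa_Q(z,z')^p\Big)^{1/p}.$$
Here $r-v/\theta=r\ep_1$ and $r<n$, so the power of $K$ is at most $K^{\ep/2}$.

Take the $L^q$ norm over $(z,z')\in B_{2R}$. Since $K\le R$, the left side controls $\|f\|_{L^q(B_R)}$. On the right, use Minkowski's inequality. Each $g_Q$ is supported in a convex set of volume $O(1/K)$, and by modulation \eqref{hyp} holds on every translate of $B_R$. Hence $\|a_Q\|_{L^q(B_{2R})}\lesssim MK^{-\ep}\|g_Q\|_p$. The $g_Q$ have disjoint supports, so
$$\|f\|_{L^q(B_R)}\lesssim_\kappa K^{-\ep/2}M\|g\|_p.$$
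The number of broad tuples is independent of $K$. For large $K$, the broad term therefore contributes at most $\frac c2M\|g\|_p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainprop}]
For $\Pi=\xi_0+LB$, let $M(\Pi)$ be the best constant in
$$\|E_\mu g\|_{L^q(\{|L^{\top}x|\le R\})}\le M(\Pi)\|g\|_p$$
for $g$ supported in $\Pi$. Put $\gamma_0=1/p'-1/q>0$. By H\"older's inequality and the two hypotheses on $\mu$,
\begin{equation}\label{triv}
M(\Pi)\lesssim R^{2n}\min\{1,|\Pi|^{\gamma_0}\}.
\end{equation}
So $\Theta=\sup_\Pi|\Pi|^{-\ep}M(\Pi)$ is finite for $0<\ep\le\gamma_0/2$. We may also assume that $R$ is large in terms of $\ep$. We claim that
\begin{equation}\label{rec2}
M(\Pi)\le\tfrac12\Theta|\Pi|^\ep+C_\ep R^\ep.
\end{equation}

Map $\Pi$ affinely onto $B$, and multiply the image of $\mu$ by $|\det L|^{-\alpha}$. This preserves $\Kn(\mu)$ and the operator norms. By John's theorem, a convex set $\Omega\subset B$ of positive volume lies in an ellipsoid of volume $O(|\Omega|)$ with semi-axes $O(1)$. The region of integration attached to that ellipsoid contains a ball of radius comparable to $R$. Hence the new measure, restricted to $B$, satisfies \eqref{hyp} with $M=C\Theta|\Pi|^\ep$.

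Take the chart system of Lemma \ref{charts} for the new measure; here $m\lesssim1$. Let $\beta$ be the least fraction greater than $\alpha$ with denominator at most $n$, and define $\ep_1$ by $\beta(1-\ep_1)=\alpha$. Then $\theta p'=q$, and every narrow set has $r\le\alpha\dim V$. Apply Lemma \ref{dich} to $z_\tau=T(G\one_\tau)(x)$, where $G=g\circ F$.

Take the threshold in \eqref{Y} small, and then take $\kappa$ small. By Lemmas \ref{limit} and \ref{gain}, together with ($*$), the narrow term has norm at most $\frac12\Theta|\Pi|^\ep$. By Lemma \ref{multi}, the broad term is
$$\lesssim_\ep R^\ep\|mhG\|_{L^p(du)}\lesssim R^\ep m^{1/p'}\|g\|_p\lesssim R^\ep\|g\|_p$$
in $L^q(B_R)$. This proves \eqref{rec2}.

Use \eqref{triv} when $|\Pi|\le R^{-4n/\gamma_0}$, and \eqref{rec2} otherwise. This gives $\Theta\le\frac12\Theta+C_\ep R^{\ep(1+4n/\gamma_0)}$. The proposition follows on taking $\Pi=B$.
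\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound is the Knapp example. For the upper bound we may assume that the inequalities on $q$ are strict. Indeed, a slight increase of $q$ costs a small power of $\delta^{-1}$ by H\"older's inequality, and it increases $\Kn_\delta$ by at most a constant factor, since $\Kn_\delta\gtrsim1$.

At a cost $O(\delta^{-k\ep})$, we may assume that $g$ is supported in a cube $\Delta$ of side at most $\delta^\ep$. The Taylor polynomial $P$ of $\Phi$ of degree $\lceil1/\ep\rceil$ satisfies $|\Phi-P|\le C_\ep\delta$ on $\Delta$. Let $\chi_t$ be the uniform probability measure on $B_t$, and put
$$\mu=P_*(\one_\Delta dy)*\chi_{(C_\ep+1)\delta}.$$
For fixed $\ep$, these measures belong to a tame family. They have bounded support and density $O(\delta^{-n})$. We can write
$$\Phi_*(g\,dy)*\chi_{\delta/10}=\tilde g\mu,\qquad\|\tilde g\|_{L^p(\mu)}\lesssim_\ep\|g\|_p,$$
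by interpolation between $p=1$ and $p=\infty$. Moreover, $|E^\Phi g|\le2|E_\mu\tilde g|$ on $B_{1/\delta}$.

Given an ellipsoid $\Pi$ with semi-axes $l_i$, enlarge them to $C_\ep'\max\{l_i,\delta\}$ to obtain $\tilde\Pi$. If $C'_\ep$ is large, then
$$\mu(\Pi)\lesssim_\ep|\Phi^{-1}(\tilde\Pi)|\,|\Pi|/|\tilde\Pi|.$$
Since $q\ge p'$, it follows that $\Kn(\mu)\lesssim_\ep\Kn_\delta$. Case (1) now follows from Proposition \ref{tame}. In case (2), divide $\mu$ by a large multiple of $\Kn_\delta^{p'}$, cover its support by boundedly many unit balls, and apply Proposition \ref{mainprop} with $R=1/\delta$.
\end{proof}

We turn to the corollaries and to the discrete form of the result.

\begin{proof}[Proof of Corollary \ref{complete}]
Suppose that for all small $t$, some cube of side $t$ is mapped into an ellipsoid of volume $O(t^Q)$. Then \eqref{knapp} forces $q\ge p'Q/k$. If $Q>kn\max\{1,p-1\}$, this gives $q>n\max\{p,p'\}$, which implies \eqref{range}. Theorem \ref{model} then applies.

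In case (2) we may take $Q=k+k^2+1>kn$. In case (1), list the nonconstant monomials in $k$ variables by increasing degree. By Taylor's theorem, we may take $Q$ to be the sum of the degrees of the first $n$ of them. The average $Q/n$ is nondecreasing in $n$ and tends to infinity. When $n=\binom{2k+1}k-1$, the list consists of all monomials of degrees $1$ to $k+1$, and $Q=k(n+1)>kn$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dec}]
Lemma \ref{taylor}, with $F=\Phi$ and $K=1/\delta$, and Theorem \ref{main} give
$$\Big(\delta^n\int_{z+B_{1/\delta}}\Big|\sum_\Delta f_\Delta\Big|^q\Big)^{1/q}\lesssim_\ep\delta^{\frac nq-\frac k{p'}-\ep}\Kn_\delta\Big(\sum_\Delta(|f_\Delta|*\omega_{1/\delta})(z)^p\Big)^{1/p}.$$
Take the $L^q$ norm in $z$ and use Minkowski's inequality.

For sharpness, let $\Pi$ have semi-axes at least $\delta$. At least $\delta^{-k}|\Phi^{-1}(\Pi)|$ of the cubes contain a point $y_\Delta\in\Phi^{-1}(\Pi)$. Put $f_\Delta(x)=e(x\cdot\Phi(y_\Delta))\psi(\delta x)$ for these cubes, and $f_\Delta=0$ for the others. These functions interfere constructively on a set of measure $\gtrsim|\Pi|^{-1}$. So the decoupling constant is $\gtrsim\delta^{n/q-k/p'}|\Phi^{-1}(\Pi)|^{1/p'}|\Pi|^{-1/q}$.
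\end{proof}

\begin{theorem}\label{discrete}
Let $\Phi,p,q$ be as in Theorem \ref{main}. Partition $[0,1]^k$ into cubes $\Delta$ of side $1/N$, and choose any points $y_\Delta\in\Delta$. Then for $R\ge N$,
$$\Big(R^{-n}\int_{B_R}\Big|\sum_\Delta a_\Delta e(x\cdot\Phi(y_\Delta))\Big|^qdx\Big)^{1/q}\lesssim_\ep N^{\frac k{p'}-\frac nq+\ep}\,\Kn_{1/N}\Big(\sum_\Delta|a_\Delta|^p\Big)^{1/p}.$$
\end{theorem}

\begin{proof}
Cover $B_R$ by $O((R/N)^n)$ balls $z+B_N$. For each of them, apply Corollary \ref{dec} to $f_\Delta(x)=a_\Delta e(x\cdot\Phi(y_\Delta))\psi((x-z)/N)$, and add the $q$th powers.
\end{proof}

\end{document}
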